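\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{keylem}[thm]{Key Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\NA}{\overline{\mathrm{NA}}}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Numerically Trivial Ahlfors Currents and the Cone Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mori's Cone Theorem is extended to the hyperplane on which the canonical class vanishes: on a compact K\"ahler manifold, every extremal ray $R$ of the dual of the K\"ahler cone with $K_X.R\le 0$ is spanned by an Ahlfors current. No sign of $K_X$ is required on the rest of the cone. Hence a nef class has a numerically trivial Ahlfors current as soon as $K_X$ is nonpositive in one of its null directions, even if no algebraic curve is numerically trivial. If $-K_X$ is nef, Kleiman's criterion holds with Ahlfors currents.
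\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Eck04}, T.~Eckl gave a corrected statement and a proof of Tsuji's Reduction Map Theorem \cite{Tsu00}. Like the nef reduction of \cite{BCE02}, Tsuji's map contracts the curves through a sufficiently general point on which a line bundle has degree zero. Nef classes are the basic case: for a metric with analytic singularities, Tsuji's intersection numbers are the degrees of a nef class on a log resolution \cite[2.7]{Eck04}.

These theorems organize the numerically trivial curves, but they do not produce any. The existence of such curves is governed by the canonical class. On an extremal ray with $K_X.R<0$ there is a rational curve, by Mori's Cone Theorem \cite{Mor82}. For $K_X.R>0$, Mumford's ruled surface shows that nothing similar holds. In the remaining case $K_X.R=0$ the ray can be irrational, and then it contains no algebraic curve. On an abelian surface such a ray still has a geometric meaning: it is the direction of a dense complex line. The purpose of this note is to show that a transcendental substitute for Mori's curve exists on every $K_X$-trivial extremal ray of every compact K\"ahler manifold.

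We use the following notion, as in \cite{Duv08,Duv17}.

\begin{Def}
Let $(X,\omega)$ be a compact K\"ahler manifold and $\mathbb D$ the unit disc. An \textbf{Ahlfors current} is a weak limit
\[ S=\lim_{k\to\infty}\frac{(f_k)_*[\mathbb D]}{\operatorname{area}f_k(\mathbb D)},
\qquad\text{where}\quad
\frac{\operatorname{length}f_k(\partial\mathbb D)}{\operatorname{area}f_k(\mathbb D)}\longrightarrow0, \]
and the $f_k$ are nonconstant holomorphic maps from neighborhoods of $\overline{\mathbb D}$ to $X$. Areas and lengths are counted with multiplicity.
\end{Def}

Such a current is positive and closed. Every entire curve $\mathbb C\to X$ gives rise to one. Conversely, by Duval's theorem \cite{Duv08}, every compact set charged by an Ahlfors current is met by an entire curve.

Let $\NA(X)\subset H^{1,1}(X,\mathbb R)^*$ be the dual of the nef cone. It is the closed cone generated by the closed positive currents of bidimension $(1,1)$ \cite[Theorem 2.1]{BDPP13}. The main result is

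\begin{thm}\label{main}
Let $X$ be a compact K\"ahler manifold. Every extremal ray $R$ of $\NA(X)$ with $K_X.R\le0$ is spanned by the class of an Ahlfors current. If $X$ is projective, the same holds for the extremal rays of the Mori cone $\NE(X)$.
\end{thm}

For $K_X.R<0$ this follows from the known Cone Theorem. The new case is $K_X.R=0$. It gives an existence theorem to go with the reduction map:

\begin{cor}\label{trivial}
Let $\alpha$ be a nef class on a compact K\"ahler manifold $X$ of dimension $n$.
\begin{itemize}
\item[(i)] Suppose that $\alpha.\gamma=0$ and $K_X.\gamma\le0$ for some nonzero $\gamma\in\NA(X)$. Then there is an Ahlfors current $S$ with $\alpha.S=0$ and $K_X.S\le0$. This applies if $\alpha$ has numerical dimension $\nu<n$ and $K_X.\alpha^\nu.\omega^{n-\nu-1}\le0$.
\item[(ii)] Suppose that $m\alpha-K_X$ is nef for some $m\ge0$. Then every class in $\NA(X)\cap\alpha^\perp$ is a finite nonnegative combination of classes of Ahlfors currents $S$ with $\alpha.S=0$.
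\end{itemize}
\end{cor}

The hypothesis of (ii) is that of the base point free theorem, without bigness and without rationality. The next statement covers all Calabi--Yau and hyperk\"ahler manifolds.

\begin{cor}\label{kleiman}
Let $X$ be a compact K\"ahler manifold with $-K_X$ nef. A real $(1,1)$-class is K\"ahler if and only if it is positive on every Ahlfors current.
\end{cor}

\begin{cor}\label{surface}
Let $\alpha$ be a nef class on a compact K\"ahler surface with $\alpha^2=0$ and $K_X.\alpha\le0$, not proportional to a rational class. Then a positive multiple of $\alpha$ is the class of an Ahlfors current.
\end{cor}

This was known for classes that come from automorphisms \cite{CDp20,CDj23} or from linear Levi-flat hypersurfaces \cite{Leq21}. It also applies, for instance, to Lesieutre's class on the plane blown up in ten very general points \cite{Les14}, where neither $K_X$ nor $-K_X$ is nef.

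The last consequence does not mention currents.

\begin{cor}\label{hyp}
Let $\pi:X\to Y$ be a holomorphic map of compact K\"ahler manifolds, with $Y$ Kobayashi hyperbolic. Then $\pi_*R=0$ for every extremal ray $R$ of $\NA(X)$ with $K_X.R\le0$.
\end{cor}

For $\pi=\mathrm{id}$ this says that a compact hyperbolic K\"ahler manifold has ample canonical bundle. That is Kobayashi's conjecture, recently proved in \cite{Ope26}, which is the closest earlier work. There one needs some entire curve, and one may assume that there are no rational curves and then that $K_X$ is nef. For Theorem~\ref{main} the cohomology class of the discs has to be prescribed, and the sign of $K_X$ is known on a single ray only.

Two things are not claimed: that the discs defining $S$ lie on one entire curve, and that numerically trivial entire curves cover $X$.

Call a class $\gamma\in\NA(X)$ \textbf{movable} if $E.\gamma\ge0$ for all pseudo-effective classes $E$. The rays in Theorem~\ref{main} that are not movable contain rational curves, by the Cone Theorem for pairs (subsection~\ref{nonmov}). For a movable ray, spanned by $\gamma$ with $\omega.\gamma=1$, the proof has four steps. Put
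\[ C=3\cdot 2^n e^{5n}. \]

\begin{itemize}
\item[(a)] Since the ray is extremal, there is a K\"ahler form $\eta$ with $\eta.\gamma<2$ such that the single inequality $\eta.S\le4C$ forces the class of an Ahlfors current $S$ to be as close to $\gamma$ as desired.

\item[(b)] There are adjoint classes whose volume jumps when a small multiple of $\omega$ is added:
\begin{lem}\label{volume}
Let $\gamma$ be movable and span an extremal ray, with $\omega.\gamma=1$ and $K_X.\gamma\le0$. Let $\eta$ be a K\"ahler form with $\eta.\gamma<2$, and let $\varepsilon>0$. Then there is a K\"ahler class $a$ such that $a-K_X$ is K\"ahler and
\[ (a+C\varepsilon\omega)^n\ge e^{5n}(a+\lambda\eta)^n\qquad\text{for all }0\le\lambda\le\varepsilon. \]
\end{lem}

\item[(c)] A jump of the volume produces a disc. Below, $T_\theta(f,r)$ is the Nevanlinna characteristic of $f$ with respect to the form $\theta$.
\begin{keylem}\label{key}
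Let $g,g'$ be K\"ahler forms on $X$ with $\Ric g\ge-g$. Put
\[ h=\log(g'^n/g^n),\qquad \sigma=g'-g-dd^ch, \]
and suppose that $H=\max h=h(x)$ is at least $5n$. Then at least one of the following holds:
\begin{itemize}
\item[(i)] there is a rational curve $\Gamma$ with $\sigma.\Gamma>0$;
\item[(ii)] there is a holomorphic map $f:\mathbb D\to X$ with $f(0)=x$ and
\[ T_g(f,1)\le H/4\le T_\sigma(f,1/2). \]
\end{itemize}
\end{keylem}

\item[(d)] Monge--Amp\`ere equations in the classes of (b) give $g$ and $g'$ for which $\sigma$ is exactly the form $C\varepsilon\omega-\lambda\eta$, which need not be positive. This gives the inequality wanted in (a). A suitable choice of $\lambda$ bounds the growth of the disc between the radii $1/2$ and $1$, and $\varepsilon\to0$ yields an Ahlfors current.
\end{itemize}

\subsubsection*{Acknowledgement}
The method of deforming an extremal disc along a holomorphic frame that is unitary on the boundary, and of estimating the determinant of this frame by the Ricci curvature, is due to \cite{Ope26}. See the exposition \cite{Iwa26}, the volume Schwarz lemma of \cite{Zha26}, and the constructions of rational curves from discs in \cite{DGX26,LSWZ26}. What is added here is a functional comparing two metrics on two circles, and the localization (a), (b), (d) at one ray. The choice of $\lambda$ in (d) follows Borel's classical growth lemma.

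\subsubsection*{Notation}
Throughout, $(X,\omega)$ is a connected compact K\"ahler manifold of dimension $n\ge1$. A closed form and its class are denoted by the same letter, and $K_X$ also stands for $c_1(K_X)$. The set
\[ \Sigma=\{y\in\NA(X):\omega.y=1\} \]
is compact and convex. A class is K\"ahler if and only if it is positive on $\Sigma$.

We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. For a K\"ahler form $g=\frac i{2\pi}\sum g_{jk}\,dz_j\wedge d\bar z_k$ we put $|v|_g^2=\sum g_{jk}v_j\bar v_k$ and $\Ric g=-dd^c\log\det(g_{jk})$.

Let $\mathbb D_r$ be the disc of radius $r$ about $0$, let $m_r$ be the mean value over $\partial\mathbb D_r$, and let $k_r(\zeta)=\log^+(r^2/|\zeta|^2)$. For a holomorphic map $f:\mathbb D\to X$, a smooth real $(1,1)$-form $\theta$ and $r<1$, put
\[ A_\theta(f,r)=\int_{\mathbb D_r}f^*\theta,\qquad
T_\theta(f,r)=\int_{\mathbb D} k_r\,f^*\theta=2\int_0^rA_\theta(f,\rho)\frac{d\rho}\rho. \]
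If $\theta$ is positive, $T_\theta(f,1)\in[0,\infty]$ is defined in the same way. Jensen's formula reads
\[ T_{dd^cu}(f,r)=m_r(u\circ f)-u(f(0)). \]

\section{Ahlfors currents and their intersection numbers}

This section collects the facts on discs that are needed, reduces Theorem~\ref{main} to movable rays, and shows that its hypotheses cannot be dropped.

\subsection{Holomorphic discs}

The first two statements are the mean value inequality and Gromov's compactness theorem; see \cite[Chapters 4 and 5]{MS12} and \cite{PW93}.

\begin{thm}\label{mean}
For every K\"ahler form $g$ there are $\hbar,c>0$ with the following property. If a holomorphic map $f:\{|\zeta-b|<\delta\}\to X$ has $g$-area $A\le\hbar$, then $|f'(b)|_g^2\le cA/\delta^2$.
\end{thm}

\begin{thm}\label{gromov}
Let $f_j:\mathbb D\to X$ be holomorphic maps whose areas are bounded on each compact subset. After passing to a subsequence, $f_j$ converges locally uniformly outside a closed discrete set $Z\subset\mathbb D$ to a holomorphic map $f:\mathbb D\to X$. Moreover there are nonzero effective cycles $\Gamma_p$, $p\in Z$, with rational components, such that
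\[ f_j^*\theta\longrightarrow f^*\theta+\sum_{p\in Z}(\theta.\Gamma_p)\,\delta_p \]
weakly as measures on $\mathbb D$, for every K\"ahler form $\theta$.
\end{thm}

Discs that are continuous up to the boundary can be deformed in all directions:

\begin{lem}\label{spray}
Let $f:\overline{\mathbb D}\to X$ be continuous and holomorphic on $\mathbb D$, and let $g$ be a K\"ahler form. Then there are a ball $B\subset\mathbb C^n$ about $0$ and a continuous map $\Phi:\overline{\mathbb D}\times B\to X$, holomorphic on $\mathbb D\times B$, such that
\begin{itemize}
\item[(i)] $\Phi(\zeta,0)=f(\zeta)$;
\item[(ii)] the vectors $e_j(\zeta)=\frac{\partial\Phi}{\partial w_j}(\zeta,0)$ form a basis of $T_{f(\zeta)}X$ for all $\zeta\in\overline{\mathbb D}$;
\item[(iii)] their Gram matrix $G$ with respect to $g$ satisfies $\frac12I\le G\le2I$ on $\partial\mathbb D$.
\end{itemize}
\end{lem}

\begin{proof}
By \cite[Theorem 1.2]{For07}, a neighborhood of the graph of $f$ in $\mathbb C\times X$ is biholomorphic, over $\mathbb C$, to an open subset of a holomorphic vector bundle on a neighborhood of $\overline{\mathbb D}$. This bundle is trivial on a slightly larger disc. Translating the graph by constant vectors gives a map $\Phi_0$ with (i) and (ii).

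Approximate its Gram matrix uniformly on $\partial\mathbb D$ by a positive definite matrix trigonometric polynomial $Q$. By the matrix Fej\'er--Riesz theorem \cite{Ros58}, $Q=M^*M$ on $\partial\mathbb D$ for a matrix polynomial $M$ that is invertible on $\overline{\mathbb D}$. Take $\Phi(\zeta,w)=\Phi_0(\zeta,M(\zeta)^{-1}w)$, on a smaller ball.
\end{proof}

By Cauchy's formula, all $w$-derivatives of $\Phi$ are continuous up to $|\zeta|=1$.

\subsection{From characteristic functions to Ahlfors currents}

Ahlfors currents satisfy $\omega.S=1$. The positive currents of mass one form a compact metrizable space, so a diagonal argument shows that the set of Ahlfors currents is compact. If $\Gamma$ is a rational curve, then $[\Gamma]/\omega.\Gamma$ is an Ahlfors current, as one sees by removing small discs from $\mathbb P^1$.

\begin{lem}\label{ahlfors}
Let $\eta$ be a K\"ahler form. Let $f_j:\mathbb D\to X$ be holomorphic maps such that $t_j=T_\omega(f_j,1/2)$ tends to infinity and
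\[ T_\eta(f_j,1/2)\le2Ct_j,\qquad T_\omega(f_j,1)\le t_j^2. \]
Then there is an Ahlfors current $S$ with $\eta.S\le4C$.
\end{lem}

\begin{proof}
Drop the index $j$. Write $A(\rho)=A_\omega(f,\rho)$, and let $\ell(\rho)$ be the length of $f(\partial\mathbb D_\rho)$. By Cauchy--Schwarz, $\ell^2\le c_0\rho A'$ with an absolute constant $c_0$.

Let $\hbar$ be the constant of Theorem~\ref{mean} for $\omega$, and let $\rho_0\le1/2$ be maximal with $A(\rho_0)\le\hbar$. Then $|f'|=O(1/\rho_0)$ on $\mathbb D_{\rho_0/2}$. Hence $T_\omega(f,\rho_0)\le c_1$, with $c_1$ independent of $j$. For large $t$ it follows that $\rho_0<1/2$ and $A(\rho_0)=\hbar$. Furthermore $A(1/2)\le T_\omega(f,1)/\log4\le t^2$. Therefore
\[ \Big(\int_{\rho_0}^{1/2}\ell\,\frac{d\rho}\rho\Big)^2
\le\int_{\rho_0}^{1/2}\frac{c_0A'}{A}\,d\rho\cdot\int_{\rho_0}^{1/2}A\,\frac{d\rho}\rho
\le c_0\,t\log(t^2/\hbar). \]
For large $t$ this gives
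\[ 2\int_{\rho_0}^{1/2}\Big(\frac{A_\eta(f,\rho)}{4C}+t^{1/4}\ell(\rho)\Big)\frac{d\rho}\rho
\le\frac t2+o(t)<t-c_1\le2\int_{\rho_0}^{1/2}A\,\frac{d\rho}\rho. \]
So for some $\rho$ both $A_\eta(f,\rho)<4CA(\rho)$ and $\ell(\rho)<t^{-1/4}A(\rho)$ hold. A subsequence of the discs $\zeta\mapsto f(\rho\zeta)$ defines $S$.
\end{proof}

\subsection{Extremal rays}

Extremality enters the construction of discs only through the following standard fact of convex geometry.

\begin{lem}\label{convex}
Let $\gamma$ be an extreme point of $\Sigma$, let $u:\Sigma\to\mathbb R$ be continuous and let $\delta>0$. Then there is a class $a\in H^{1,1}(X,\mathbb R)$ with $a.y>u(y)$ for all $y\in\Sigma$ and $a.\gamma<u(\gamma)+\delta$.
\end{lem}

\begin{proof}
The convex hull $Q$ of the graph of $u$ is compact. Since $\gamma$ is extreme, the only point of $Q$ over $\gamma$ is $(\gamma,u(\gamma))$. So $(\gamma,u(\gamma)+\delta)\notin Q$, and some affine function $l(y)+bs$ of $(y,s)$ is negative on $Q$ and positive at this point. Comparing its values at the two points over $\gamma$ gives $b>0$. The affine function $-l/b$ satisfies both inequalities. On the hyperplane $\omega.y=1$ it is given by a class $a$.
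\end{proof}

\subsection{The case of rays that are not movable}\label{nonmov}

The following is the Cone Theorem for generalized klt pairs on a manifold. It is proved in \cite[Theorem 0.5]{HP24}, building on \cite{CH20}, under the hypothesis that a compact K\"ahler manifold is uniruled exactly when its canonical class is not pseudo-effective. This hypothesis is the main theorem of \cite{Ou25}.

\begin{thm}\label{klt}
Let $\mu:X'\to X$ be a composition of blow ups with smooth centers. Let $B'$ be an $\mathbb R$-divisor on $X'$ with simple normal crossing support, coefficients less than $1$, and $\mu_*B'\ge0$. Let $\beta'$ be a nef class with $K_{X'}+B'+\beta'=\mu^*\xi$ for a class $\xi$ on $X$. Then every extremal ray of $\NA(X)$ on which $\xi$ is negative is spanned by a rational curve.
\end{thm}

It is used only in the next proposition.

\begin{prop}\label{rational}
An extremal ray $R$ of $\NA(X)$ with $K_X.R\le0$ that is not movable is spanned by a rational curve.
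\end{prop}

\begin{proof}
Some pseudo-effective class $E$ is negative on $R$. After adding a small multiple of $\omega$ it is big. It then contains a K\"ahler current with analytic singularities \cite{Dem92}. On a log resolution, $\mu^*E=F+\beta$ with $F$ an effective $\mathbb R$-divisor and $\beta$ nef. For small $s>0$, Theorem~\ref{klt} applies to $B'=sF-K_{X'/X}$, $\beta'=s\beta$ and $\xi=K_X+sE$. Finally $\xi.R<0$.
\end{proof}

\subsection{A counterexample for $K_X$-positive rays}

\begin{lem}\label{vertical}
Let $\pi:X\to Y$ be a holomorphic map to a compact hyperbolic K\"ahler manifold $(Y,\omega_Y)$. Then $\pi^*\omega_Y.S=0$ for every Ahlfors current $S$ on $X$.
\end{lem}

\begin{proof}
Holomorphic discs in $Y$ satisfy a linear isoperimetric inequality \cite{Duv08}. So the area of $\pi f_k(\mathbb D)$ is at most a constant times the length of $f_k(\partial\mathbb D)$. Divide by the area of $f_k(\mathbb D)$.
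\end{proof}

Let $X=\mathbb P(V)$, where $V$ is a stable bundle of rank $2$ and degree $0$ on a curve of genus $q\ge2$, as in Mumford's example. The cone $\NA(X)$ is spanned by the fibre $F$ and the tautological class $\xi$, and $K_X.\xi=2q-2$. By Lemma~\ref{vertical}, the class of every Ahlfors current is a multiple of $F$. Hence the condition $K_X.R\le0$ in Theorem~\ref{main} cannot be omitted. Neither can extremality, since $K_X$ vanishes on $\xi+(q-1)F$.

\section{The Cone Theorem}

\subsection{The volume and movable rays}

The proof of Lemma~\ref{volume} uses Popovici's form of the holomorphic Morse inequality.

\begin{thm}[\cite{Pop16}]\label{morse}
If $a$ and $b$ are nef classes with $a^n>n\,a^{n-1}.b$, then $a-b$ is big.
\end{thm}

Apply Lemma~\ref{convex} with $u(y)=\max(K_X.y,\ \varepsilon\,\eta.y)$ and $\delta=\varepsilon$. Since $K_X.\gamma\le0$, we have $u(\gamma)<2\varepsilon$. So there is a class $a$ with $a.\gamma<3\varepsilon$ such that $a-K_X$ and $a-\varepsilon\eta$ are K\"ahler. In particular $a$ is K\"ahler, and
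\[ (a+\lambda\eta)^n\le(2a)^n=2^na^n\qquad\text{for }0\le\lambda\le\varepsilon. \]

The class $a-3\varepsilon\omega$ is negative on the movable class $\gamma$, so it is not big. Theorem~\ref{morse} gives $a^n\le3n\varepsilon\,a^{n-1}.\omega$. Hence
\[ (a+C\varepsilon\omega)^n\ge nC\varepsilon\,a^{n-1}.\omega\ge\frac C3\,a^n=e^{5n}2^na^n. \]
This proves Lemma~\ref{volume}.

\subsection{The Key Lemma}

Suppose that both conclusions of Key Lemma~\ref{key} fail. Consider
\[ \mathcal K=\{f:\mathbb D\to X\text{ holomorphic}:\ f(0)=x,\ T_g(f,1)\le H/4\} \]
and the functional
\[ F(f)=2\,T_g(f,1)-T_{g'}(f,1/2). \]
It is bounded on $\mathcal K$, because $g'$ is bounded by a multiple of $g$. It vanishes on the constant disc.

\smallskip
\noindent\textbf{Step 1.} $F$ attains its minimum on $\mathcal K$.

\begin{proof}
Let $f_j$ be a minimizing sequence. For $\rho<1$,
\[ A_g(f_j,\rho)\le\frac{H}{4\log(1/\rho^2)}. \]
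So Theorem~\ref{gromov} applies and gives $f$, $Z$ and $\Gamma_p$. The bound tends to $0$ with $\rho$, hence $0\notin Z$. Thus $f_j\to f$ smoothly near $0$, and $f(0)=x$.

For $\rho<1$ the weight $k_\rho$ is continuous outside $0$ and has compact support in $\mathbb D$. Therefore, for $\theta=g$ and $\theta=g'$,
\[ T_\theta(f_j,\rho)\longrightarrow T_\theta(f,\rho)+\sum_pk_\rho(p)\,\theta.\Gamma_p. \]
Letting $\rho\to1$ gives
\[ \liminf T_g(f_j,1)\ge T_g(f,1)+\sum_pk_1(p)\,g.\Gamma_p. \]
In particular $f\in\mathcal K$. Since (i) fails, $g'.\Gamma_p-g.\Gamma_p=\sigma.\Gamma_p\le0$. Together with $k_{1/2}\le k_1$ this yields $F(f)\le\liminf F(f_j)$.
\end{proof}

From now on $f$ is a minimizer. By Jensen's formula,
\[ T_{g'}(f,1/2)=T_g(f,1/2)+T_\sigma(f,1/2)+m_{1/2}(h\circ f)-H. \]
We have $F(f)\le0$ and $T_g(f,1/2)\le T_g(f,1)$. Since (ii) fails, it follows that
\begin{equation}\label{small}
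T_g(f,1)+H-m_{1/2}(h\circ f)\le T_\sigma(f,1/2)<H/4.
\end{equation}
As $h\le H$, this shows in particular that $T_g(f,1)<H/4$.

\smallskip
\noindent\textbf{Step 2.} $f$ extends continuously to $\overline{\mathbb D}$.

\begin{proof}
Fix $b\in\mathbb D$ and put
\[ P(\zeta)=\frac{1+\bar b\zeta}{1-\bar b\zeta},\qquad \tau_s(\zeta)=\zeta e^{-sP(\zeta)}. \]
Then $\re P>0$ on $\overline{\mathbb D}$, and $\re P\le7$ on $\mathbb D_{3/4}$. For small $s>0$ the map $\tau_s$ is $\mathcal C^1$-close to the identity, so it maps $\mathbb D$ injectively into itself. For $z=\tau_s(\zeta)$ we have
\[ \log|z|^2=\log|\zeta|^2-2s\re P(\zeta). \]

By change of variables, $T_g(f\circ\tau_s,1)=\int\kappa_s\,f^*g$, where $\kappa_s=k_1\circ\tau_s^{-1}$ on $\tau_s(\mathbb D)$ and $\kappa_s=0$ elsewhere. We have $0\le\kappa_s\le k_1$, so $f\circ\tau_s\in\mathcal K$. Moreover $(k_1-\kappa_s)/s\to2\re P$ pointwise on $\mathbb D\setminus\{0\}$. By Fatou's lemma,
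\[ \liminf_{s\to0}\frac{T_g(f,1)-T_g(f\circ\tau_s,1)}s\ge2\int_{\mathbb D}\re P\,f^*g. \]
For small $s$ we also have $\mathbb D_{1/2}\subset\tau_s(\mathbb D_{3/4})$. Hence $k_{1/2}\circ\tau_s^{-1}\ge k_{1/2}-14s$ on $\mathbb D_{1/2}$, and
\[ T_{g'}(f,1/2)-T_{g'}(f\circ\tau_s,1/2)\le14s\,A_{g'}(f,1/2). \]
Now $F(f)\le F(f\circ\tau_s)$ implies
\[ 4\int_{\mathbb D}\re P\,f^*g\le14\,A_{g'}(f,1/2). \]
The right hand side does not depend on $b$.

Put $\delta=1-|b|$. On the disc $|\zeta-b|<\delta/2$,
\[ \re P(\zeta)=\frac{1-|b\zeta|^2}{|1-\bar b\zeta|^2}\ge\frac{\delta}{(5\delta/2)^2}=\frac4{25\delta}. \]
So the area of $f$ on this disc is $O(\delta)$. By Theorem~\ref{mean},
\[ |f'(b)|_g=O\big((1-|b|)^{-1/2}\big). \]
Integrating along radii and circles, as in the Hardy--Littlewood lemma, shows that $f$ is H\"older continuous of exponent $1/2$ on $\mathbb D$.
\end{proof}

Take $\Phi$, $e_j$ and $G$ from Lemma~\ref{spray}, and let $G'$ be the Gram matrix of the $e_j$ with respect to $g'$. Put
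\[ f_w(\zeta)=\Phi(\zeta,\zeta w),\qquad \Delta=\sum_j\frac{\partial^2}{\partial w_j\,\partial\bar w_j}. \]
Then $f_0=f$, and $f_w(0)=x$ for all $w\in B$.

\smallskip
\noindent\textbf{Step 3.} $m_{1/2}(\tr G')\le16n$.

\begin{proof}
Let $\theta$ be $g$ or $g'$. Its pull back to $\mathbb D\times B$ under $(\zeta,w)\mapsto f_w(\zeta)$ can be written as $dd^cv$. By Jensen's formula, $T_\theta(f_w,\rho)=m_\rho(v(\cdot,w))-v(0,w)$ for $\rho<1$. Since $\partial f_w/\partial w_j$ vanishes at $\zeta=0$,
\begin{equation}\label{levi}
\Delta\,T_\theta(f_w,\rho)=m_\rho\Big(\sum_j\Big|\frac{\partial f_w}{\partial w_j}\Big|_\theta^2\Big).
\end{equation}

We claim that for $\theta=g$ this also holds with $\rho=1$, near $w=0$. Write $U_\rho(w)=T_g(f_w,\rho)$, and let $b_\rho(w)$ be the right hand side of (\ref{levi}). As $\rho\to1$, the functions $U_\rho\ge0$ increase to $U_1$. The functions $b_\rho$ converge to $b_1$ locally uniformly with all derivatives.

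Newtonian potentials of cut-offs of the $b_\rho$ give functions $N_\rho$ on a smaller ball, with $\Delta N_\rho=b_\rho$ and $N_\rho\to N_1$ in $\mathcal C^2$. The harmonic functions $U_\rho-N_\rho$ are uniformly bounded below, and they are bounded at $0$. By Harnack's inequality they are locally uniformly bounded. So $U_1-N_1$ is finite and harmonic, which proves the claim.

In particular $U_1$ is continuous near $0$. Since $U_1(0)<H/4$, the disc $f_w$ lies in $\mathcal K$ for small $w$. Thus the smooth function $w\mapsto F(f_w)$ has a local minimum at $0$. At $w=0$ we have $\partial f_w/\partial w_j=\zeta e_j$, so
\[ 0\le\Delta F(f_w)|_{w=0}=2\,m_1(\tr G)-\tfrac14\,m_{1/2}(\tr G'). \]
Finally $\tr G\le2n$ on $\partial\mathbb D$.
\end{proof}

\noindent\textbf{Step 4.} $m_{1/2}(\tr G')>16n$.

\begin{proof}
The $e_j$ form a holomorphic frame over $\mathbb D$. Hence
\[ dd^c\log\det G=-f^*\Ric g\le f^*g. \]
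Integrate against $k_\rho-k_{1/2}\ge0$ and let $\rho\to1$. This gives
\[ m_1(\log\det G)-m_{1/2}(\log\det G)\le T_g(f,1). \]
On $\partial\mathbb D$ we have $\det G\ge2^{-n}$, and everywhere $\det G'=e^{h\circ f}\det G$. By (\ref{small}),
\[ m_{1/2}(\log\det G')\ge m_{1/2}(h\circ f)-T_g(f,1)-n\log2>\tfrac34H-n\log2. \]
Now use $\tr G'\ge n(\det G')^{1/n}$, the convexity of the exponential function, and $H\ge5n$:
\[ m_{1/2}(\tr G')\ge\frac n2\,e^{3H/(4n)}\ge\frac n2\,e^{15/4}>16n. \qedhere \]
\end{proof}

Steps 3 and 4 contradict each other, so Key Lemma~\ref{key} is proved.

\subsection{Proof of Theorem~\ref{main}}

Let $\gamma\in\Sigma$ span $R$. By Proposition~\ref{rational} we may assume that $\gamma$ is movable. Since the set of Ahlfors currents is compact, it suffices to find one whose class lies in a given open neighborhood $W$ of $\gamma$ in $\Sigma$.

Choose a continuous function $u\ge1$ on $\Sigma$ with $u(\gamma)=1$ and $u\ge4C$ outside $W$. Lemma~\ref{convex} gives a class $\eta$ with $\eta.\gamma<2$ and $\eta.y>u(y)$ on $\Sigma$. The class $\eta-\omega$ is K\"ahler, so we can represent $\eta$ by a K\"ahler form $\eta\ge\omega$. Every $y\in\Sigma$ with $\eta.y\le4C$ lies in $W$. It remains to prove the following

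\smallskip
\noindent\textit{Claim.} There is an Ahlfors current $S$ with $\eta.S\le4C$.

\smallskip
\noindent\textbf{Step 1.} The metrics.

Fix $\varepsilon>0$. Take $a$ from Lemma~\ref{volume}, and a K\"ahler form $\beta$ in the class $a-K_X$. Put $\theta=\beta-\Ric\omega$, a form in the class $a$. By the theorem of Aubin and Yau \cite{Aub78,Yau78} there are smooth functions $\varphi_\lambda$, for $0\le\lambda\le\varepsilon$, and $\psi$, such that
\[ g_\lambda=\theta+\lambda\eta+dd^c\varphi_\lambda,\qquad g'=\theta+C\varepsilon\omega+dd^c\psi \]
are K\"ahler forms with
\[ g_\lambda^n=e^{\varphi_\lambda}\omega^n,\qquad g'^n=e^\psi\omega^n. \]
It follows that
\[ \Ric g_\lambda=\Ric\omega-dd^c\varphi_\lambda=-g_\lambda+\beta+\lambda\eta\ge-g_\lambda. \]
For the pair $g=g_\lambda$ and $g'$, the data of the Key Lemma are
\[ h=\psi-\varphi_\lambda,\qquad\sigma=C\varepsilon\omega-\lambda\eta. \]
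Put $H(\lambda)=\max(\psi-\varphi_\lambda)$. Then $\int g'^n\le e^{H(\lambda)}\int g_\lambda^n$, so Lemma~\ref{volume} gives $H(\lambda)\ge5n$.

If $\lambda'<\lambda$, then $g_{\lambda'}\le g_\lambda$ at a maximum point of $\varphi_{\lambda'}-\varphi_\lambda$. The equations then show that this maximum is at most $0$. So $\varphi_{\lambda'}\le\varphi_\lambda$ on $X$. In particular $H(\lambda)\le H(0)$ for all $\lambda$.

\smallskip
\noindent\textbf{Step 2.} There is $\lambda\in[\varepsilon/2,\varepsilon]$ such that $\lambda'=\lambda-\varepsilon/H(\lambda)$ is positive and $H(\lambda')\le2H(\lambda)$.

Put $\lambda_0=\varepsilon$ and $\lambda_{j+1}=\lambda_j-\varepsilon/H(\lambda_j)$. Stop as soon as $H(\lambda_{j+1})\le2H(\lambda_j)$. Up to that point $H(\lambda_j)\ge5n\cdot2^j$. Hence all the numbers constructed are at least $\varepsilon-2\varepsilon/(5n)>\varepsilon/2$. The process does stop, because $H$ is bounded by $H(0)$. Take $\lambda=\lambda_j$.

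\smallskip
\noindent\textbf{Step 3.} The discs.

Apply the Key Lemma to $g_\lambda$ and $g'$, with $\lambda$ as in Step 2 and $H=H(\lambda)$. In case (i) there is a rational curve with $C\varepsilon\,\omega.\Gamma>\lambda\,\eta.\Gamma$. Then $\eta.\Gamma<2C\,\omega.\Gamma$, and $S=[\Gamma]/\omega.\Gamma$ proves the Claim. So we may assume that case (ii) occurs for every $\varepsilon$.

Let $f$ be the resulting disc, with center $x$, and put $t=T_\omega(f,1/2)$. Then
\[ C\varepsilon\,t-\lambda\,T_\eta(f,1/2)\ge H/4. \]
Since $\lambda\ge\varepsilon/2$, this implies
\begin{equation}\label{inner}
t\ge\frac H{4C\varepsilon},\qquad T_\eta(f,1/2)\le2Ct.
\end{equation}

It remains to bound the characteristic at radius $1$. The function $p=\varphi_\lambda-\varphi_{\lambda'}$ is nonnegative. Since $\psi-\varphi_\lambda$ attains its maximum at $x$,
\[ p(x)=(\psi-\varphi_{\lambda'})(x)-H\le H(\lambda')-H\le H. \]
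We have $g_\lambda=g_{\lambda'}+(\varepsilon/H)\eta+dd^cp$. For $\rho<1$, Jensen's formula therefore gives
\[ \frac\varepsilon H\,T_\eta(f,\rho)\le T_{g_\lambda}(f,\rho)-m_\rho(p\circ f)+p(x)\le\frac{5H}4. \]
Using $\omega\le\eta$ and (\ref{inner}), we obtain
\begin{equation}\label{outer}
T_\omega(f,1)\le\frac{5H^2}{4\varepsilon}\le20\,C^2\varepsilon\,t^2.
\end{equation}

Now let $\varepsilon\to0$, keeping $\eta$ fixed. As $H\ge5n$, we have $t\to\infty$ by (\ref{inner}). By (\ref{inner}) and (\ref{outer}), Lemma~\ref{ahlfors} applies. This proves the Claim, and with it the theorem for $\NA(X)$.

\smallskip
Finally let $X$ be projective, and choose $\omega$ in an ample class. Restriction to divisor classes maps $\NA(X)$ onto a cone in $N_1(X)$. This cone is closed, since $\Sigma$ is compact. Its dual is the cone of nef divisor classes, so it equals $\NE(X)$. The preimage in $\Sigma$ of an extremal ray of $\NE(X)$ is a nonempty compact face, and hence contains an extreme point of $\Sigma$. The sign of $K_X$ at this point is its sign on the ray, so the first part applies. \hfill$\Box$

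\subsection{Proof of the corollaries}

Recall that every point of a compact convex set in finite dimension is a convex combination of finitely many extreme points.

\begin{proof}[Proof of Corollary~\ref{trivial}]
The set $\Sigma\cap\alpha^\perp$ is a face of $\Sigma$, so its extreme points are extreme in $\Sigma$. In case (i), $K_X$ is nonpositive on at least one of them. In case (ii), it is nonpositive on all of them. Apply Theorem~\ref{main}. For the last assertion of (i), take $\gamma=\alpha^\nu.\omega^{n-\nu-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{kleiman}]
By Theorem~\ref{main}, every extreme point of $\Sigma$ is the class of an Ahlfors current. A class that is positive on these is positive on $\Sigma$, hence K\"ahler. The converse is clear.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{surface}]
On a surface, $\NA(X)$ is the pseudo-effective cone. It suffices to show that $\alpha$ spans an extremal ray. Let $\alpha=\gamma_1+\gamma_2$ with $\gamma_i$ pseudo-effective. By Zariski decomposition \cite{Bou04}, $\gamma_i=P_i+N_i$ with $P_i$ nef and $N_i$ an effective $\mathbb R$-divisor. Since $\alpha^2=0$, the class $\alpha$ is orthogonal to $P_i$ and to all components of $N=N_1+N_2$. By the Hodge index theorem, $P_i$ is a multiple of $\alpha$. Hence so is the class of $N$.

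Suppose that $N\ne0$. Then $\alpha$ lies in the kernel of the intersection form on the span of the components of $N$. This kernel is defined over $\mathbb Q$, and by the Hodge index theorem it has dimension at most one. So $\alpha$ is proportional to a rational class, contrary to the hypothesis. Thus $N=0$, and both $\gamma_i$ are multiples of $\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{hyp}]
By Theorem~\ref{main}, $R$ is spanned by an Ahlfors current $S$. By Lemma~\ref{vertical}, the positive current $\pi_*S$ has mass zero.
\end{proof}

\end{document}
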